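# Near-Optimal Sorting with Persistent Comparison Faults under Strong Stochastic Transitivity

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how to sort $n$ elements from noisy comparisons that cannot be repeated. Each pair has its own unknown error probability. We assume only strong stochastic transitivity (SST): a larger element is at least as likely as a smaller one to beat any given opponent. The *weighted dislocation* of an element is the Euclidean distance between its vector of winning probabilities and the vector belonging to its output position. Exhaustive search keeps this quantity polylogarithmic on average, while the best published polynomial-time guarantee is $\tilde O(n^{1/12})$.

We close this gap. For every $1\le b\le n$, we sort in $\tilde O(nb)$ time with average weighted dislocation $\tilde O(\sqrt{n/b})$ and maximum weighted dislocation $\tilde O(\sqrt n/b^{1/4})$, with high probability. Both bounds are optimal up to logarithmic factors among all algorithms making $nb$ comparisons.

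As a consequence, every SST matrix can be estimated in $\tilde O(n^2)$ time with squared Frobenius error $\tilde O(n)$ outside the rows and columns of $n/\log n$ elements. This is the minimax rate. Thus the conjectured statistical-computational gap for SST matrices can involve only a vanishing fraction of the elements.

## 1 Introduction

In sorting with *persistent* comparison faults, each pair of elements receives one random outcome, and asking again returns the same answer. Braverman and Mossel [BM08] gave a polynomial-time algorithm when errors have a fixed probability $p<1/2$. For $p<1/4$, Geissmann, Leucci, Liu and Penna [GLLP25] obtained optimal maximum and total dislocation in $O(n\log n)$ time. They also allow the error probability to depend on the pair, within a restricted range below $1/4$.

Similar elements, however, may be almost impossible to tell apart. The standard nonparametric model for this situation is *strong stochastic transitivity* [SBGW17]. Identify the elements with their ranks, and let $M_{xy}$ be the probability that $x$ beats $y$. The matrix $M$ is unknown, and the only assumption is that its rows satisfy $M_1\le\dots\le M_n$ coordinatewise. This covers uniform errors as well as the Bradley–Terry and Thurstone models.

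Ordinary dislocation cannot be controlled here, since every comparison might be a fair coin. A misplacement is instead charged by its effect on the winning probabilities. If $x$ is output at position $\operatorname{pos}(x)$, its *weighted dislocation* is
$$\operatorname{wd}(x)=\|M_{\operatorname{pos}(x)}-M_x\|_2 .$$
For uniform errors and a misplaced $x$, we have $\operatorname{wd}(x)^2=(1-2p)^2\,(|\operatorname{pos}(x)-x|-\frac12)$.

The usual loss in the SST literature is $\sum_x\operatorname{wd}(x)^2$, which also governs the squared Frobenius error of estimating $M$. Its optimal order is $\tilde\Theta(n)$, attained in exponential time [SBGW17, MPW20]. Polynomial-time bounds have improved from $n^{3/2}$ to $n^{5/4}$ and then to $n^{7/6}$, and a gap has been conjectured to remain; see the survey [CV25]. The bound $n^{7/6}$ allows almost every element to have polynomially large weighted dislocation.

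> **Question 1.** Can an efficient algorithm place a typical element as accurately as exhaustive search?

On a fixed instance with probabilities bounded away from $0$ and $1$, no algorithm can reliably order $x$ and $y$ when $\|M_x-M_y\|_2$ is a small constant. An algorithm that knew $M$ and all other ranks could order them once this distance is logarithmic.

> **Question 2.** How close can an efficient algorithm come to this threshold without that knowledge?

Finally, reading all outcomes already takes quadratic time.

> **Question 3.** What accuracy is possible within a given running time?

### 1.1 Our contributions

We give an algorithm, ChunkSort, that takes a budget $b\le n$ and runs in $\tilde O(nb)$ time. For every SST matrix it has the following guarantees, with high probability.

- The total weighted dislocation is $\tilde O(n\sqrt{n/b})$ and the maximum is $\tilde O(\sqrt n/b^{1/4})$ (Theorem 5). Both are optimal up to logarithmic factors (Theorems 16 and 17). This answers Questions 1 and 3.
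- For $b=n$ and every $\delta>0$, there is a set of at most $\delta n$ elements outside which *all* pairs with $\|M_x-M_y\|_2\ge\operatorname{polylog}(n)/\delta$ are correctly ordered. This answers Question 2 up to that set and logarithmic factors.
- For $b=n$, the output yields an estimate of $M$ with squared error $\tilde O(n/\delta)$ outside the rows and columns of $\delta n$ elements (Theorem 14).

| Time | Total weighted dislocation | Squared Frobenius error | Reference |
|---|---|---|---|
| exponential | $\tilde O(n)$ | $\tilde O(n)$ | [SBGW17, MPW20] |
| polynomial | $\tilde O(n^{5/4})$ | $\tilde O(n^{3/2})$ | [SBGW17, CM19] |
| polynomial | $\tilde O(n^{9/8})$ | $\tilde O(n^{5/4})$ | [MPW20] |
| polynomial | $n^{13/12+o(1)}$ | $n^{7/6+o(1)}$ | [LM20] |
| polynomial | $\tilde O(n^{13/12})$ | $\tilde O(n^{7/6})$ | [PCV24] |
| $\tilde O(n^2)$ | $\tilde O(n)$ | $\tilde O(n)$ outside $n/\log n$ elements | **this paper** |
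| any | $\Omega(n)$ | $\Omega(n)$, even outside $n/\log n$ elements | Section 7 |

*Table 1. Bounds with about one observation per pair. Earlier dislocation bounds follow from bounds on squares by Cauchy–Schwarz. Several earlier results allow some pairs to be resampled.*

We do not obtain squared error $\tilde O(n)$ on the whole matrix, and the algorithm does not identify the exceptional elements. Our logarithmic factors are large. For uniform errors, the algorithm of [GLLP25] remains much faster.

### 1.2 Other related work

Comparing elements by weighted counts of wins, and refining rows and columns in turn, goes back to [MPW20, LM20]. When the column order is *known*, Liu and Moitra [LM20] and Pilliat, Carpentier and Verzelen [PCV23] rank the rows near-optimally, by combining dimension reduction with spectral methods. Section 5 adapts this strategy and the nonnegative spectral weights of [PCV24]. Our main new ingredient is the analysis in Section 4, which removes the need to know either order.

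Graf, Carpentier and Verzelen [GCV24] estimate individual level sets optimally. This gives the minimax rate for matrices with few distinct values. Our random batches, and the split into even and odd groups, are borrowed from [GLLP25]. The maximum weighted dislocation is studied in [MPW20]; our upper bound on it is the familiar guarantee of counting wins.

### 1.3 Organization of the paper

Section 2 fixes the model. Sections 3–5 proceed from the top down: ChunkSort calls LearnTests, which calls SpectralTest. Section 6 estimates $M$, and Section 7 proves the lower bounds.

## 2 Preliminaries

**Basic notation.** We take $n$ sufficiently large and put $\tau=\lceil\log_2 n\rceil$. The notation $\tilde O$ hides fixed powers of $\tau$. *With high probability* (w.h.p.) means with probability $1-e^{-\Omega(\tau^2)}$, so polynomially many such events hold together. Real arithmetic has unit cost.

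We write $\|\cdot\|$ for the Euclidean or operator norm, and $\|a\|_X$ for the norm of $a$ restricted to $X$. Inequalities and absolute values of vectors are coordinatewise. Put $a(J)=\sum_{j\in J}a(j)$ and $\operatorname{osc}_Ja=\max_Ja-\min_Ja$.

For an interval $I$ of an ordered set, $I^{(k)}$ is $I$ without its $k$ smallest and $k$ largest elements. The *depth* of $x\in I$ is the largest $k$ with $x\in I^{(k)}$. A family of sets has *overlap* $\omega$ if no point lies in more than $\omega$ of them.

We use the Chernoff bound in the following form.

> **(S)** Let $f$ have entries in $[0,1]$ and sum $F$. If $V$ contains each index independently with probability $q$, and $qF\ge\tau^2/2$, then $f(V)\ge qF/2$ w.h.p.

**Our error model.** The variable $Y_{xy}=1-Y_{yx}\in\{0,1\}$ indicates that $x$ beats $y$. Outcomes of distinct pairs are independent. We set $Y_{xx}=1/2$ and $M=\mathbb EY$. By SST, $M_{xy}$ is nondecreasing in $x$ and nonincreasing in $y$. Algorithms first shuffle their input, so tie-breaking does not depend on the errors.

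For an interval $I=[x,y]$, put $\Delta_I=M_y-M_x$, and put $\Delta_\emptyset=0$. This vector has entries in $[0,1]$ and total variation at most $2$. In particular, $\|\Delta_I\|^2\le\|\Delta_I\|_1$. For a family $\mathcal F$ of intervals with overlap $\omega$, telescoping gives
$$\sum_{J\in\mathcal F}\|\Delta_J\|_1\le\omega n,\qquad \sum_{J\in\mathcal F}\operatorname{osc}_J\Delta_I\le2\omega. \tag{1}$$

**Tests.** A *test* is a vector $w\ge0$ with $\|w\|\le1$. The *true score* of $x$ is $\langle w,M_x\rangle$, which is nondecreasing in $x$. Its *observed score* is $\langle w,Y_x\rangle$. An observed score is *accurate* if it is within $\tau$ of the true score. By Hoeffding's inequality, this holds w.h.p. when $w$ is independent of the comparisons involving $x$.

A family of tests defines the pseudometric
$$d(x,y)=\max_w|\langle w,M_x-M_y\rangle|,$$
with $d=0$ for the empty family. If $x\le u\le v\le y$, then $d(u,v)\le d(x,y)$.

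**Lemma 1.** *Suppose each test comes with accurate scores on some subset of $V$. A procedure Arrange orders $V$ in time nearly linear in $|V|$ plus the number of scores. Two elements are correctly ordered whenever their true scores differ by more than $4\tau$ in a test observed on both.*

*Proof.* For a test with observed scores $s(x)$, sort the numbers $s(x)\pm\tau$, putting lower ends first among ties. Join them by a directed path. Add arcs from $s(x)-\tau$ to $x$ and from $x$ to $s(x)+\tau$. Do this for every test.

There is a path from $x$ to $y$ through no other element exactly when $s(y)>s(x)+2\tau$ in some test. This forces $x<y$. The graph is therefore acyclic, and any topological order has the required property. ∎

## 3 Our Sorting Algorithm

ChunkSort learns tests on a random sample and applies them to the remaining elements. It relies on the following theorem, proved in Section 4.

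**Theorem 2.** *Given a set $X$ of $m\le n$ elements, LearnTests runs in $\tilde O(m^2)$ time and compares only elements of $X$. It returns $\tilde O(m)$ tests supported on $X$. All observed scores of an outside element can be computed in $\tilde O(m)$ time. W.h.p., there is a function $g:X\to[0,\infty)$ with $g(X)=\tilde O(m)$ such that*
$$\|M_x-M_y\|_X\le g(x)+g(y)\qquad\text{for all }x,y\in X\text{ with }d(x,y)\le4\tau.$$

### 3.1 Algorithm description

Increasing $b$ if necessary, we assume $b\ge\tau^3$.

> **ChunkSort$(b)$**
> 1. Put each element independently into one of $X_1,X_2,X_3$, with probability $q=b/(3n)$ each, or otherwise into none.
> 2. For $c=1,2,3$, run LearnTests$(X_c)$ and add the test $\mathbf 1_{X_c}/\sqrt{|X_c|}$. Observe these tests on all elements outside $X_c$.
> 3. Return the order produced by Arrange from all these scores.

If some $X_c$ is empty or has more than $b$ elements, or any call of Arrange finds a cycle, we stop and return an arbitrary order. W.h.p. this does not happen.

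### 3.2 Algorithm analysis

**Lemma 3.** *ChunkSort takes $\tilde O(nb)$ time.*

*Proof.* Learning takes $\tilde O(b^2)$ time. Scoring and arranging take $\tilde O(b)$ time per element. ∎

Let $d^c$ be the pseudometric of the tests from $X_c$. We extend Theorem 2 from the sample to all elements.

**Lemma 4.** *W.h.p., there is $g_c\ge0$ with $g_c([n])=\tilde O(n\sqrt{n/b})$ such that $d^c(x,y)\le4\tau$ implies*
$$\|M_x-M_y\|\le g_c(x)+g_c(y)\qquad\text{and}\qquad\|M_x-M_y\|^2=\tilde O(n/\sqrt b).$$

*Proof.* Write $X=X_c$ and $\lambda=\lceil\tau^2/q\rceil=\tilde O(n/b)$. By (S), every interval of length $\lambda$ meets $X$, and every interval $I$ satisfies
$$\|\Delta_I\|^2\le\lambda+\tfrac2q\|\Delta_I\|_X^2,\qquad \|\Delta_I\|_1\le\lambda+\tfrac2q\Delta_I(X). \tag{2}$$
Let $x<y$ and $d^c(x,y)\le4\tau$. The added test gives $\Delta_{[x,y]}(X)\le4\tau\sqrt b$, so (2) proves the second claim.

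Let $x^-\le x\le x^+$ be the nearest elements of $X$ on each side of $x$, using $1$ or $n$ if none exists. Extend the function $g$ of Theorem 2 by zero, and set
$$g_c(x)=\|\Delta_{[x^-,x^+]}\|+\sqrt\lambda+\sqrt{2/q}\,\big(g(x^-)+g(x^+)\big).$$
If $[x,y]$ misses $X$, it lies in $[x^-,x^+]$ and the first claim holds. Otherwise $x\le x^+\le y^-\le y$, with $x^+,y^-\in X$ and $d^c(x^+,y^-)\le4\tau$. The claim then follows from the triangle inequality, (2) and Theorem 2.

The intervals $[x^-,x^+]$ have overlap $O(\lambda)$. By (1) and Cauchy–Schwarz, the first two terms of $g_c$ sum to $O(n\sqrt\lambda)$. The third sums to $O(\lambda g(X)/\sqrt q)=\tilde O(n\sqrt{n/b})$. ∎

**Theorem 5.** *For every SST matrix and every $1\le b\le n$, ChunkSort runs in $\tilde O(nb)$ time. W.h.p., the following hold.*

1. *The total weighted dislocation is $\tilde O(n\sqrt{n/b})$, and the maximum is $\tilde O(\sqrt n/b^{1/4})$.*
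2. *There is $\beta=\tilde O(\sqrt{n/b})$ such that, for every $\delta>0$, one can remove at most $\delta n$ elements so that all remaining pairs with $\|M_x-M_y\|>\beta/\delta$ are correctly ordered.*

*Proof.* Put $G=g_1+g_2+g_3$. Tests from $X_c$ depend only on comparisons inside $X_c$, so all scores in step 2 are accurate w.h.p.

Any two elements both lie outside some $X_c$. If they are output in the wrong order, Lemma 1 gives $d^c(x,y)\le4\tau$, and hence $\|M_x-M_y\|\le G(x)+G(y)$. Markov's inequality proves part 2 with $\beta=2G([n])/n$.

Suppose $\operatorname{pos}(x)>x$. Some $y\ge\operatorname{pos}(x)$ must precede $x$, so $d^c(x,\operatorname{pos}(x))\le d^c(x,y)\le4\tau$ for some $c$. The case $\operatorname{pos}(x)<x$ is symmetric. Lemma 4 now bounds the maximum and gives $\operatorname{wd}(x)\le G(x)+G(\operatorname{pos}(x))$. Summing over $x$ proves part 1. ∎

## 4 Learning the Tests

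In this section we rename $X$ as $[m]$ and restrict $M$ to it. Thus (1) holds with $m$ in place of $n$.

### 4.1 High-level ideas

To rank rows well, we need to know which columns to aggregate. That requires ranking the columns, which is the same problem.

To break this circle, consider intervals $I$ and $J$ that the tests fail to split. Suppose two rows deep inside $I$ differ on $J$. If the difference is spread over $J$, it shows in their sums over $J$. If it is concentrated on a few columns, monotonicity makes those columns stand out in their sums over $I$. Either way, one side can be refined using only the coarse order of the other. Lemma 11 makes this quantitative.

The argument needs a phase in which neither side makes much progress. No single phase need work for all elements. However, the uncertainty interval of an element can halve only $\tau$ times, so each row and column share such a phase.

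Refinement uses the following subroutine, analysed in Section 5.

**Theorem 6.** *Let $W$ be a set of $h\le n$ elements with an unknown order, and let $N\le2n$ be a power of two. Suppose we observe $y_x=a_x+z_x\in\mathbb R^N$ for $x\in W$, where:*

- *each $a_x\in[0,1]^N$ has nonincreasing coordinates, and $a_x\le a_{x'}$ for $x<x'$;*
- *the $z_x$ are independent, and $\mathbb Ee^{\langle u,z_x\rangle}\le e^{\|u\|^2/8}$ for all $u$.*

*For an interval $U$ of $W$, put $\nabla_U=a_{\max U}-a_{\min U}$, with $\nabla_\emptyset=0$. Let $\theta\ge\tau$ and $\kappa\ge1$ be $\tilde O(1)$.*

*In $\tilde O(hN)$ time, SpectralTest returns a vector $w\ge0$ with $\|w\|\le1$ and $\tilde O(h)$ constant pieces. W.h.p., every interval $U$ with $|U|\ge h/\kappa$ and $\langle w,\nabla_U\rangle\le\theta$ satisfies*
$$k\|\nabla_{U^{(k)}}\|^2=\tilde O(h+\|\nabla_U\|_1)\qquad\text{for all }k\ge2\tau^3.$$

### 4.2 Algorithm description

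Let $N$ be the least power of two with $N\ge m$, and set
$$T=2\tau+1,\qquad r_t=12\tau(T+2-t),\qquad\theta=4Tr_1,\qquad\kappa=96T.$$

> **LearnTests.** Distribute the elements independently and uniformly among $2T$ batches $R_1,C_1,\dots,R_T,C_T$. In phase $t=1,\dots,T$:
> 1. Arrange $R_t$ and $C_t$ separately, using all tests from earlier phases. Cut each order greedily into *chunks*. A new chunk starts whenever adding the next element would make the observed scores of some test span more than $r_t$.
> 2. For $\pi\in\{0,1\}$, define a linear map $P_\pi:\mathbb R^m\to\mathbb R^N$. To obtain $P_\pi a$, list in order the chunks of $C_t$ whose index has parity $\pi$. For each such chunk $B$, write $|B|$ copies of $a(B)/|B|$. Pad with zeros.
> 3. For each $\pi$ and each union $W$ of at most $8T+2$ consecutive chunks of $R_t$, run SpectralTest on $(P_\pi Y_x)_{x\in W}$. If it returns $w$, add the test $P_\pi^{\mathsf T}w$.

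The maps $P_\pi$ have nonnegative entries and do not increase the $\ell_1$ norm. Moreover,
$$\|P_0a\|^2+\|P_1a\|^2=\sum_{B\text{ chunk of }C_t}\frac{a(B)^2}{|B|}\le\|a\|^2. \tag{3}$$
So step 3 does produce tests.

Each element lies in $O(T^2)$ of the sets $W$. There are therefore $\tilde O(m)$ tests, and the vectors $w$ have $\tilde O(m)$ pieces in total. To score an element $x$, compute $P_\pi Y_x$ and its prefix sums for every phase and parity. All its scores then take $\tilde O(m)$ time. The time bounds of Theorem 2 follow.

### 4.3 Analysis

Let $\ell$ be the power of two in $[2T\tau^3,4T\tau^3)$. If $m<\ell$, Theorem 2 holds with $g=\sqrt\ell$, so assume $m\ge\ell$.

Tests made before phase $t$ depend only on comparisons among earlier batches. Hence all scores in step 1 are accurate w.h.p. By (S), w.h.p. every batch $V$ also satisfies
$$f(V\cap J)\ge\frac{f(J)}{4T}\qquad\text{whenever }f(J)\ge\ell, \tag{4}$$
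for all intervals $I,J$ and $f\in\{\mathbf 1,\Delta_I\}$. We work on these events.

For $1\le t\le T+1$, let $d_t$ be the pseudometric of the tests made before phase $t$. Thus $d_1\le\dots\le d_{T+1}=d$. For an interval $I$, let $N_t(I)$ be the interval of elements within $d_t$-distance $r_t+2\tau$ of $I$.

**Lemma 7.** *Let $V$ be $R_t$ or $C_t$, and let $I$ be an interval.*

1. *The shortest run of chunks containing $I\cap V$ lies in $N_t(I)$.*
2. *If $I$ has $d_t$-diameter at most $r_t-10\tau$, this run has at most two chunks.*
3. *If two chunks are not adjacent, every element of the earlier one is smaller than every element of the later one.*

*Proof.* An element outside $I$ placed between two elements of $I$ is out of order with one of them. It is therefore within distance $4\tau$ of $I$. Each chunk has diameter at most $r_t+2\tau$. These facts prove part 1.

In part 2, the stretch from the first to the last element of $I\cap V$ has diameter at most $r_t-2\tau$. Its observed scores span at most $r_t$, so it cannot contain a whole chunk together with the next element.

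An inverted pair spans an interval of diameter at most $4\tau$. Thus part 2 implies part 3. ∎

By part 3, the coordinates of $P_\pi M_x$ are nonincreasing. The comparisons between $R_t$ and $C_t$ are first used in step 3. Conditional on the earlier steps, Hoeffding's lemma and (3) therefore verify the hypotheses of Theorem 6 with $a_x=P_\pi M_x$. We assume from now on that all calls of SpectralTest succeed.

#### Cells

Call an interval *quiet* in phase $t$ if its $d_{t+1}$-diameter is at most $r_t-10\tau$. Call an interval $U$ *settled* in phase $t$ if $|N_t(U)|\le6|U|$ and at least one of the following holds:

- $|U|<4\ell$;
- $U$ is covered by $2T$ quiet intervals and has $d_{t+1}$-diameter at most $2Tr_1$.

Let $K$ be a power of two and let $c\in[m]$ be a multiple of $K$. Take the union of all intervals $U\ni c$ that are settled in phase $t$ and have $K\le|U|<2K$. If nonempty, this union is a *cell*. Let $\mathcal C(t,K)$ be the family of these cells, indexed by $c$.

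**Lemma 8.** *The family $\mathcal C(t,K)$ has at most $m/K$ cells. Each cell $I$ satisfies $K\le|I|<4K$ and $|N_t(I)|\le24K$, and the sets $N_t(I)$ have overlap $O(1)$. If $K\ge4\ell$, then $I$ has $d_{t+1}$-diameter at most $\theta$, and $I\cap R_t$ lies in a run of at most $8T+2$ chunks.*

*Proof.* The first claims follow from $I\subseteq(c-2K,c+2K)$ and $N_t(I)\subseteq(c-12K,c+12K)$.

Let $K\ge4\ell$. The cell is the union of two settled intervals through $c$, namely those reaching farthest left and farthest right. This gives the diameter bound and a cover by $4T$ quiet intervals. By Lemma 7(2), $I$ meets at most $8T$ chunks. By Lemma 7(3), it meets every chunk between the first and last of these, except possibly the second and the next to last. ∎

For a cell $J$, let $J^+$ be $J$ extended by $\ell$ elements on each side, within $[m]$.

**Lemma 9.** *Suppose $x\le y$ and $d(x,y)\le4\tau$. For every $j\in[m]$, there are a phase $t$ and cells $I\in\mathcal C(t,K)$, $J\in\mathcal C(t,K')$ with $[x,y]\subseteq I$, $j\in J^+$ and $K'\ge\ell$.*

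*Proof.* For an interval $H$, define $H_{T+2}=H$ and $H_s=N_s(H_{s+1})$ for $s=T+1,\dots,1$. These intervals are nested, so $|H_t|>2|H_{t+1}|$ for at most $\tau$ phases $t$.

For $s\ge t+1$, the interval $[\max H_{s+1},\max H_s]$ has $d_s$-diameter at most $r_s+2\tau\le r_t-10\tau$. It is thus quiet in phase $t$. Consequently, the *right arm* $[\max H,\max H_{t+1}]$ is covered by $T$ quiet intervals and has $d_{t+1}$-diameter at most $Tr_1$. The same holds for the left arm.

Apply this construction to $F=\{x\}$ and to an interval $H\ni j$ of length $\ell$. Since $T>2\tau$, some phase $t$ has both $|F_t|\le2|F_{t+1}|$ and $|H_t|\le2|H_{t+1}|$. Then $F_{t+1}$ is settled and contains $[x,y]$.

If $|H_{t+1}|<4\ell$, then $H_{t+1}$ is settled, contains $j$, and has length at least $\ell$. Otherwise its longer arm $U$ has $|U|\ge\frac38|H_{t+1}|\ge\ell$. Since $N_t(U)\subseteq H_t$, this arm is settled, and $j$ is within $\ell$ of it.

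Every settled interval with length in $[K,2K)$ contains a multiple of $K$, and so lies in a cell of $\mathcal C(t,K)$. ∎

#### From sums over cells to individual entries

Fix $t,K,K'$ with $K'\ge\ell$. In the next two lemmas, $I$ ranges over $\mathcal C(t,K)$ and $J$ over $\mathcal C(t,K')$.

**Lemma 10.** *For every $k\ge8\ell$,*
$$k\sum_I\sum_J\frac{\Delta_{I^{(k)}}(J)^2}{|J|}=\tilde O(m).$$

*Proof.* Fix $I$ with $I^{(k)}\ne\emptyset$, and put $\Delta=\Delta_{I^{(k)}}$. Then $k<2K$ and $K\ge4\ell$.

Let $U=I\cap R_t$, and let $W$ be the shortest run of chunks containing $U$. By Lemmas 7 and 8, the algorithm processes $W$, and $|W|\le24K$. By (4), $|U|\ge K/(4T)\ge|W|/\kappa$. The two tests produced from $W$ vary by at most $\theta$ on $I$. So Theorem 6 applies to $U$ for both parities.

Put $k^*=\lceil k/(8T)\rceil\ge2\tau^3$. By (4), $U$ contains more than $k^*$ of the $k$ smallest elements of $I$, and likewise of the $k$ largest. Hence $0\le P_\pi\Delta\le\nabla_{U^{(k^*)}}$. Theorem 6 and (3) give
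$$k\sum_B\frac{\Delta(B)^2}{|B|}=\tilde O(K+\|\Delta_I\|_1), \tag{5}$$
where $B$ ranges over the chunks of $C_t$.

The chunks meeting $J$ lie in $N_t(J)$. Their total size is thus at most $24|J|$, and each chunk meets $O(1)$ cells $J$. By Cauchy–Schwarz,
$$\sum_J\frac{\Delta(J\cap C_t)^2}{|J|}=O\Big(\sum_B\frac{\Delta(B)^2}{|B|}\Big). \tag{6}$$

If $\Delta(J)\ge\ell$, or if $\min_J\Delta\ge\Delta(J)/(2|J|)$, then (4) gives $\Delta(J)\le8T\Delta(J\cap C_t)$. Every other $J$ satisfies $\Delta(J)^2/|J|\le2\ell\operatorname{osc}_J\Delta$, and these terms sum to $O(\ell)$ by (1). Together with (5) and (6), this gives
$$k\sum_J\frac{\Delta(J)^2}{|J|}=\tilde O(K+\|\Delta_I\|_1).$$
Sum over $I$, using (1) and Lemma 8. ∎

Define
$$E(I,k)=\sum_J\sum_{j\in J^+}\Delta_{I^{(k)}}(j)^2.$$
The next lemma applies Lemma 10 twice, once with rows and columns exchanged.

**Lemma 11.** *For every power of two $k\ge16\ell$, we have $\sum_IE(I,k)=\tilde O(mK/k^2)$.*

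*Proof.* We may assume $k<2K$. Fix $I$ with $I^{(k)}\ne\emptyset$, and put $\Delta=\Delta_{I^{(k)}}$ and $\Delta'=\Delta_{I^{(k/2)}}$.

On each side of $I$ there are $k/2$ elements of depth in $[k/2,k)$. Let $D$ be the average of their rows on the upper side minus the average on the lower side. Then $\Delta\le D\le\Delta'$. For $j<j'$, we have $M_{ij}-M_{ij'}=\Delta_{[j,j']}(i)\ge0$. Therefore
$$|D(j)-D(j')|\le\frac2k\,\Delta_{[j,j']}(I). \tag{7}$$

Consider $j\in J$ of depth at least $16\ell$. Let $k'$ be the largest power of two not exceeding either this depth or $|J|/4$. Then $k'\ge8\ell$, and at most $8k'$ elements of $J$ receive a given $k'$. The interval $J^{(k')}$ contains $j$ and at least half of $J$. It therefore contains a point where $D\le2\Delta'(J)/|J|$. By (7),
$$\Delta(j)\le\frac{2\Delta'(J)}{|J|}+\frac2k\,\Delta_{J^{(k')}}(I).$$
There are at most $34\ell$ other points $j\in J^+$, and each satisfies $\Delta(j)\le\Delta'(J)/|J|+\operatorname{osc}_{J^+}\Delta$.

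The intervals $J^+$ have overlap $O(1)$ and size at most $3|J|$. Squaring and summing, with (1), gives
$$E(I,k)=O\Big(\sum_J\frac{\Delta'(J)^2}{|J|}+\ell+\frac1{k^2}\sum_{k'}k'\sum_J\Delta_{J^{(k')}}(I)^2\Big).$$

Now sum over $I$. The first term contributes $\tilde O(m/k)$ by Lemma 10, and the second contributes $\tilde O(m/K)$. Since $K\ge\ell$, Lemma 10 also applies with $K$ and $K'$ exchanged. As $|I|<4K$, it gives
$$k'\sum_{I,J}\Delta_{J^{(k')}}(I)^2=\tilde O(mK)$$
for each of the $O(\tau)$ values of $k'$. All three contributions are $\tilde O(mK/k^2)$. ∎

*Proof of Theorem 2.* For $x\in I$, let $k_I(x)$ be the depth of $x$ rounded down to a power of two, or $0$ if the depth is below $16\ell$. Define
$$g(x)=\sum_{t,\,K,\,K'\ge\ell}\ \ \sum_{I\in\mathcal C(t,K):\,x\in I}\sqrt{E(I,k_I(x))},$$
where $E$ refers to the triple $(t,K,K')$. There are $O(\tau^3)$ triples.

Suppose $x\le y$ and $d(x,y)\le4\tau$. Any cell $I\supseteq[x,y]$ has $[x,y]\subseteq I^{(k)}$ for $k=\min\{k_I(x),k_I(y)\}$. By Lemma 9, every coordinate of $M_y-M_x$ is accounted for in one of the corresponding sums $E(I,k)$. Hence $\|M_y-M_x\|\le g(x)+g(y)$.

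It remains to sum $g$. Fix a triple. For a power of two $k\ge16\ell$, at most $2k$ elements of $I$ have $k_I(x)=k$. By Cauchy–Schwarz and Lemma 11, their contribution over all $I$ is at most
$$2k\sum_I\sqrt{E(I,k)}\le2k\sqrt{\frac mK\cdot\tilde O\Big(\frac{mK}{k^2}\Big)}=\tilde O(m).$$
At most $32\ell$ elements of $I$ have $k_I(x)=0$, and $E(I,0)=O(\|\Delta_I\|_1)$. By (1) and Cauchy–Schwarz, these also contribute $\tilde O(m)$. ∎

## 5 SpectralTest

This section proves Theorem 6. We first reduce the dimension to $\tilde O(h)$. We then repeatedly extract the main directions of variation among elements whose scores are still close.

We use the following guarantee for randomized simultaneous iteration [MM15, Theorem 1].

> Given an $s\times s'$ matrix $A$ and an integer $\rho$, one can compute a matrix $V$ with at most $\rho$ orthonormal columns such that $\|A-AVV^{\mathsf T}\|\le2\sigma_{\rho+1}(A)$ with probability at least $99/100$. The time is $ss'\cdot\operatorname{poly}(\rho,\log(ss'))$.

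Here $\sigma_i$ is the $i$-th largest singular value. If $\rho\ge\min\{s,s'\}$, we take a basis of the row space.

### 5.1 Algorithm description

The Haar vector of a dyadic interval of length $s\ge2$ equals $s^{-1/2}$ on its left half, $-s^{-1/2}$ on its right half, and zero elsewhere. These vectors and the normalized constant vector form an orthonormal basis. Set
$$\rho=260\tau^3,\qquad\Gamma=4\kappa\rho\tau^4(6\tau+1)^2.$$

> **SpectralTest**
> 1. Distribute $W$ independently and uniformly among $W_0,\dots,W_\tau$.
> 2. For each support length, keep the $h$ Haar vectors $\psi$ with the largest $\sum_{x\in W_0}\langle\psi,y_x\rangle$, or all of them if there are fewer. Cut $[N]$ at the ends and midpoints of their supports. Let $\Pi$ be the projection that averages over each resulting piece.
> 3. Put $w_0=0$. In round $i=1,\dots,\tau$, start with $w_i=w_{i-1}$. For each closed interval with endpoints in $\theta\mathbb Z$ and length at most $6\tau\theta$:
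>    - Let $S$ be the set of $x\in W_i$ for which $\langle w_{i-1},y_x\rangle$ lies in this interval.
>    - If $|S|\ge h/(4\tau\kappa)$, run the procedure of [MM15] $\tau^2$ times on the matrix with rows $(\Pi y_x)_{x\in S}$, working within the range of $\Pi$. Add $|v|/\Gamma$ to $w_i$ for every returned column $v$.
> 4. Return $w=w_\tau$.

A score lies in at most $(6\tau+1)^2$ of the intervals. Thus at most $4\tau\kappa(6\tau+1)^2$ intervals qualify per round, and at most $\Gamma$ unit vectors are used in total. It follows that $\|w\|\le1$ and that the time is $\tilde O(hN)$. Each $w_i$ is nonnegative and constant on the $O(h\tau)$ pieces.

### 5.2 Analysis

The following events hold w.h.p.

- Every interval of $W$ of length $k\ge\tau^3$ contains at least $k/(4\tau)$ elements of each $W_i$. This is (S).
- The noise in each sum of step 2 is at most $\tau\sqrt h$, and the noise in each score of step 3 is at most $\tau$. Here we use that $w_{i-1}$ is independent of the noise on $W_i$.
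- For $i\ge1$, the matrix with rows $(\Pi z_x)_{x\in W_i}$ has norm at most $\nu=\tau\sqrt{h+\operatorname{rank}\Pi}=\tilde O(\sqrt h)$. Indeed, $\Pi$ is independent of this noise. A union bound over $1/4$-nets of the two unit spheres gives failure probability at most $2\cdot9^{h+\operatorname{rank}\Pi}e^{-\nu^2/2}$.
- For each processed set $S$, at least one of the $\tau^2$ runs succeeds.

We first show that projecting loses little.

**Lemma 12.** *For every interval $U$ of $W$ and every $k\ge\tau^3$,*
$$k\|\nabla_{U^{(2k)}}\|^2\le k\|\Pi\nabla_{U^{(k)}}\|^2+\tilde O(h+\|\nabla_U\|_1).$$

*Proof.* Assume $U^{(2k)}\ne\emptyset$. Consider the elements of $W_0$ whose depth in $U$ lies in $[k,2k)$. Let $D$ be the average of their $a_x$ on the upper side minus the average on the lower side. Then $0\le\nabla_{U^{(2k)}}\le D\le\nabla_{U^{(k)}}$.

The projection $\Pi$ has nonnegative entries, and its range contains the constants and the kept Haar vectors. Therefore
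$$\|\nabla_{U^{(2k)}}\|^2\le\|D\|^2\le\|\Pi\nabla_{U^{(k)}}\|^2+\sum_{\psi\text{ not kept}}\langle\psi,D\rangle^2.$$

Fix a support length $s$. Since $a_x$ is nonincreasing, its coefficients at this length are nonnegative and sum to at most $\sqrt s/2$. Put $c_\psi=\sum_{x\in W_0}\langle\psi,a_x\rangle$. Then
$$|\langle\psi,D\rangle|\le\frac{4\tau}kc_\psi,\qquad\sum_\psi c_\psi\le h\sqrt s,\qquad\sum_\psi|\langle\psi,D\rangle|\le\min\Big\{\sqrt s,\frac{\|D\|_1}{\sqrt s}\Big\}.$$
If $\psi$ is not kept, then $h$ other vectors $\psi'$ have $c_{\psi'}\ge c_\psi-2\tau\sqrt h$. Hence $c_\psi\le\sqrt s+2\tau\sqrt h$.

The minimum above is at most $\sqrt{\|D\|_1}$. So the discarded vectors of length $s$ contribute at most
$$\frac{4\tau}k\Big(\|D\|_1+2\tau\sqrt{h\|D\|_1}\Big).$$
Sum over the $O(\tau)$ lengths and use $\|D\|_1\le\|\nabla_U\|_1$. ∎

Define
$$\phi(U)=\max_{k\ge\tau^3}\sqrt k\,\|\Pi\nabla_{U^{(k)}}\|.$$
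This quantity is monotone under inclusion of intervals.

**Lemma 13.** *The matrix with rows $(\Pi a_x)_{x\in U}$ is within Frobenius distance $\phi(U)/\sqrt{128\tau}$ of a matrix of rank at most $\rho$.*

*Proof.* Keep the at most $2\tau^3$ rows of depth below $\tau^3$. For each $k=2^i\tau^3$, at most $2k$ rows have depth in $[k,2k)$. Any two of them have squared distance at most $\phi(U)^2/k$.

Scan these rows in order. Open a new group whenever the squared distance from the current group's first row exceeds $\phi(U)^2/(256\tau^2k)$. For nonnegative vectors, $\|u+v\|^2\ge\|u\|^2+\|v\|^2$. Hence there are at most $256\tau^2+1$ groups.

Replace each row by the first of its group. The squared error is at most $\phi(U)^2/(128\tau^2)$ for each $k$, and there are at most $\tau$ values of $k$. At most $2\tau^3+\tau(256\tau^2+1)\le\rho$ distinct rows remain. ∎

*Proof of Theorem 6.* Let $U$ satisfy the hypotheses. We may assume $|U|\ge\tau^3$. Fix $x_0\in U$ and define the intervals
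$$U_i=\big\{x\in W:\ |\langle w_i,a_x-a_{x_0}\rangle|\le(1+3(\tau-i))\theta\big\}.$$
Since $0=w_0\le w_1\le\dots\le w_\tau$, we have $W=U_0\supseteq\dots\supseteq U_\tau\supseteq U$.

Consider round $i$. The observed scores of $U_i\cap W_i$ lie within $(1+3(\tau-i))\theta+\tau$ of $\langle w_{i-1},a_{x_0}\rangle$. Round this range outward to multiples of $\theta$. The resulting interval has length at most $6\tau\theta$, and its set $S$ satisfies
$$U_i\cap W_i\subseteq S\subseteq U_{i-1}.$$
In particular $|S|\ge|U|/(4\tau)$, so $S$ is processed.

Let $A$ have rows $(\Pi a_x)_{x\in S}$, and let $V$ come from a successful run. By Lemma 13, the $(\rho+1)$-st singular value of the observed matrix is at most $\phi(U_{i-1})/\sqrt{128\tau}+\nu$. Thus
$$\|A-AVV^{\mathsf T}\|\le\frac{2\phi(U_{i-1})}{\sqrt{128\tau}}+3\nu. \tag{8}$$

Take $k\ge\tau^3$ with $U_i^{(k)}\ne\emptyset$. Average $\Pi a_x$ over the elements of $W_i$ among the $k$ largest of $U_i$, and subtract the corresponding average for the $k$ smallest. Call the result $D$. Then $D\ge\Pi\nabla_{U_i^{(k)}}\ge0$, and $D=A^{\mathsf T}u$ with $\|u\|^2\le8\tau/k$. By (8),
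$$\sqrt k\,\|D-VV^{\mathsf T}D\|\le\tfrac12\phi(U_{i-1})+3\nu\sqrt{8\tau}.$$
Since $D\ge0$ and $\Pi w_i=w_i$, summing over the columns $v$ of $V$ gives
$$\|V^{\mathsf T}D\|\le\sum_v\langle|v|,D\rangle\le\Gamma\langle w_i,D\rangle\le6\tau\theta\Gamma.$$
As $k\le h$, we conclude that $\phi(U_i)\le\frac12\phi(U_{i-1})+\tilde O(\sqrt h)$.

Initially $\phi(U_0)\le\sqrt{hN}\le2n$. After $\tau$ rounds, $\phi(U)\le\phi(U_\tau)=\tilde O(\sqrt h)$. Lemma 12, applied with $\lfloor k/2\rfloor$, completes the proof. ∎

## 6 Estimating the Error Probabilities

We combine ChunkSort with soft wavelet thresholding [DJ94].

**Theorem 14.** *In $\tilde O(n^2)$ time one can compute estimates $\hat M_{xy}$ for all pairs with the following property. W.h.p., for every $\delta\in(0,1]$ there is a set $G$ of at least $(1-\delta)n$ elements with*
$$\sum_{x,y\in G}(\hat M_{xy}-M_{xy})^2=\tilde O(n/\delta).$$

*Proof.* Run ChunkSort$(n)$, and let $\sigma(i)$ be the element at position $i$. Put $Y'_{ij}=Y_{\sigma(i)\sigma(j)}$ and $M'_{ij}=M_{\sigma(i)\sigma(j)}$. Pad all matrices with zeros to the next power of two.

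We use the two-dimensional Haar basis. It consists of the normalized constant matrix and three products on each dyadic square. In each product, one factor is a Haar vector and the other is a Haar vector or a normalized indicator. Our estimate of $M'$ shrinks every coefficient of $Y'$ toward zero by $\tau$, stopping at zero.

*The signal.* Each nonconstant coefficient of $M$ is at most the sum of the absolute differences of adjacent entries in its square. To see this, pair entries half a side apart in a direction where the sign changes. By monotonicity, these differences sum to $O(n)$ over the whole matrix. Hence the coefficients of $M$ have $\ell_1$ norm $O(n\tau)$.

*The noise.* W.h.p., for every permutation and every set of $n$ basis matrices, the corresponding squared coefficients of $Y'-M'$ sum to at most $n\tau^2$. Indeed, Hoeffding's inequality and a $1/2$-net bound the failure probability by $n!\,(4n^2)^n\,5^ne^{-n\tau^2/4}$. Apart from the $n$ largest, all noise coefficients therefore have absolute value at most $\tau$.

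*The misplacements.* Put $e_i=\operatorname{wd}(\sigma(i))$, extended by zero, and $\bar e=\frac1n\sum_ie_i=\tilde O(1)$. Write $M'-M=E+E'$, where $E_{ij}=M_{\sigma(i)\sigma(j)}-M_{i\sigma(j)}$. Row $i$ of $E$ and column $i$ of $E'$ both have norm $e_i$.

Call a dyadic interval *bad* if the average of $e$ on it exceeds $\bar e/\delta$. The maximal bad intervals are disjoint, so they cover at most $\delta n$ positions. Let $G'$ be the remaining positions in $[n]$. Call a basis matrix *relevant* if its square meets $G'\times G'$. Neither side of such a square is bad.

If $I$ is not bad and $u$ equals $\pm|I|^{-1/2}$ on $I$ and zero elsewhere, then
$$\|E^{\mathsf T}u\|^2\le e(I)^2/|I|\le\bar e\,e(I)/\delta.$$
By Bessel's inequality, the relevant coefficients of $E$ have squared sum $O(\tau n\bar e^2/\delta)$. The same holds for $E'$.

*Conclusion.* Suppose a coefficient $c$ is perturbed by at most $\tau$. Shrinking recovers it with error at most $\min\{|c|,2\tau\}$, and so with squared error at most $2\tau|c|$. Shrinking is also $1$-Lipschitz, which handles $E$, $E'$ and the $n$ largest noise coefficients.

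Thus the relevant coefficients of our estimate are within squared distance $\tilde O(n/\delta)$ of those of $M$. The same bound holds for the entries on $G'\times G'$. On that set, $M'-M$ has squared norm at most $4\sum_{i\in G'}e_i^2\le4n\bar e^2/\delta$. Take $G=\sigma(G')$. ∎

The theorem also covers Bernoulli observations of an $n\times n$ matrix $A$ that is monotone after two unknown permutations, as in crowdsourcing. Form a tournament on its rows and columns. Let row $i$ beat column $j$ if the observation or an independent fair coin equals $1$, and decide all other pairs by fair coins. This tournament is SST, and its cross entries are $(1+A_{ij})/2$.

## 7 Lower Bounds

The bounds below hold for adaptive randomized algorithms with unlimited computation. They use the standard methods of Le Cam and Assouad.

Take two instances with probabilities $p_e,p'_e\in[1/4,3/4]$, indexed by pairs of input names. By the chain rule, the divergence between the two transcripts satisfies
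$$\mathrm{KL}\le\frac{16}3\sum_e\Pr(e\text{ is compared})\,(p_e-p'_e)^2, \tag{9}$$
where the probability refers to the first instance. Their total variation distance is $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$. If the instances are equally likely, any rule for distinguishing them errs with probability at least $(1-\mathrm{TV})/2$.

**Lemma 15.** *Let $M$ have entries in $[1/4,3/4]$, and let the input order be random. Every algorithm misorders $x$ and $y$ with probability at least $\frac12-2\|M_x-M_y\|$, even if it knows $M$ and all other ranks.*

*Proof.* Exchange the names of $x$ and $y$. The squared changes in (9) sum to $2\|M_x-M_y\|^2$, so $\mathrm{TV}\le4\|M_x-M_y\|$. ∎

For uniform errors with $p=2/5$, any rule therefore misorders a given adjacent pair with probability above $1/5$. Apply this to $\lfloor n/2\rfloor$ disjoint adjacent pairs. Every estimate of $M$ is off by at least $1/10$ on a fifth of them in expectation, and deleting an element removes at most one pair. The expected squared error thus remains $\Omega(n)$ after deleting any $n/20$ elements.

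**Theorem 16.** *Let $1\le b\le n$. For every algorithm making at most $nb$ comparisons, there is an SST instance on which at least $n/16$ elements, in expectation, have weighted dislocation $\Omega(\sqrt{n/b})$.*

*Proof.* Let $M_{xy}=\frac12+\frac{x-y}{4n}$, so that $\|M_x-M_y\|=|x-y|/(4\sqrt n)$. Put $s=\lfloor n/(5\sqrt b)\rfloor$, and choose at least $n/4$ disjoint pairs $\{x,x+s\}$. Exchange the names in each pair independently with probability $1/2$.

Flipping one exchange affects only comparisons touching that pair, and changes their probabilities by at most $s/(2n)$. On average, a pair is touched by at most $8b$ comparisons. By (9), the average divergence is at most $32/75$. By concavity, the average total variation distance is at most $1/2$.

At least a quarter of the pairs are therefore inverted in expectation. Each inverted pair contains an element displaced by at least $s/2$ positions. ∎

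**Theorem 17.** *Let $1\le b\le n$. For every algorithm making at most $nb$ comparisons, there is an SST instance on which the maximum weighted dislocation is $\Omega(\sqrt n/b^{1/4})$ with probability at least $1/2$.*

*Proof.* Choose the largest element $z$ uniformly. Call each other element *weak* independently with probability $\varepsilon=1/(3\sqrt b)$, and give the weak elements the lowest ranks. Let $z$ beat weak elements with probability $3/4$, and make all other comparisons fair. This matrix is SST.

Given only $z$, its comparisons are independent with mean $\frac12+\frac\varepsilon4$. Compare this distribution with the one in which all outcomes are fair. Under the latter, $z$ takes part in at most $2b$ comparisons on average. By (9), the average divergence is at most $2/27$. Hence $z$ is placed last with probability at most $1/n+1/5$.

With probability $1-o(1)$ there are at least $\varepsilon n/2$ weak elements. In that case, any other position gives $\operatorname{wd}(z)\ge\frac14\sqrt{\varepsilon n/2}$. ∎

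For $b=n$, Theorem 17 shows that some exceptional elements in Theorem 5(2) are unavoidable.
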